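\documentclass{amsart}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\begin{center}
\Large{The simultaneous Pell equations $x^{2}-ay^{2}=y^{2}-bz^{2}=1$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Abstract.
A conjecture of Yuan predicts that the equations $x^2-ay^2=1$ and $y^2-bz^2=1$ never have two common solutions in positive integers. We prove this for all pairs of positive integers $(a,b)$ outside an effectively computable finite set. The proof combines a Thue--Siegel argument in several variables with a lower bound for linear forms in logarithms in which just one of the numbers is close to $1$.

\section{Introduction}

Since the work of Baker and Davenport \cite{BD}, it has been possible to solve a given pair of simultaneous Pell equations. Bounding the number of solutions independently of the coefficients is more delicate. For distinct positive integers $a$ and $b$, Masser and Rickert \cite{MR} showed that
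$$
x^2-az^2=1,\qquad y^2-bz^2=1
$$
has at most $16$ solutions in positive integers. Bennett \cite{Ben} lowered this to three, and Bennett, Cipu, Mignotte and Okazaki \cite{BCMO} to two, which is sharp.

The correct bound is not known for the companion system
\begin{equation}\label{pell}
x^2-ay^2=1,\qquad y^2-bz^2=1 .
\end{equation}
Cipu and Mignotte \cite{CM} proved that it has at most two positive solutions, whereas a conjecture going back to Yuan (see \cite{Y1}, \cite{Y2}, \cite{CM} and \cite{HZ}) predicts at most one. The conjecture was proved for $a=4t(t+1)$ by Yuan \cite{Y2} and for $a=4t^2-1$ by Cipu \cite{Ci}. More recently, Hilgart and Ziegler \cite{HZ} proved it when $b$ is sufficiently large in terms of $a$, and verified it when $a\le 10^4$ and $b\ge a$ (their letters $a$ and $b$ are interchanged). Each of these results requires $a$ to have a special shape or to be small compared with $b$. We will remove both restrictions.

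\begin{thm}\label{main}
There is an effectively computable absolute constant $C_1$ such that, if $a$ and $b$ are positive integers with $\max\{a,b\}>C_1$, then the system (\ref{pell}) has at most one solution in positive integers $(x,y,z)$.
\end{thm}

The conjecture is thus reduced to a finite computation. We have not calculated $C_1$, which would be far too large for that computation to be practical, and so we do not exclude finitely many exceptions.

Define polynomials $T_k$ and $U_k$, of degrees $k$ and $k-1$, by
$$
T_k(X)+U_k(X)\sqrt{X^2-1}=\big(X+\sqrt{X^2-1}\big)^k .
$$
Theorem \ref{main} will be deduced from the following result, in which all four variables are free.

\begin{thm}\label{cheb}
There is an effectively computable absolute constant $C_2$ such that, if $m,n\ge2$ are integers and $k,l\ge3$ are odd integers with
\begin{equation}\label{eq}
n\,U_k(m)=T_l(n),
\end{equation}
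then $m<n^{C_2}$.
\end{thm}

For large $n$ we use the Thue--Siegel principle that one good approximation controls all the others (see e.g. \cite{Bo}). Its applications to Pell equations in \cite{Ri}, \cite{MR} and \cite{Ben} rest on Pad\'e approximation in one variable. For general $a$ and $b$, they need a solution that is already large compared with the coefficients. The least solution $(m,n,z)$ of (\ref{pell}) need not be large in this sense, but it supplies two small numbers, $1/m$ and $1/n$. We give each its own variable, and obtain the necessary nonvanishing from the Wronskian argument of Roth \cite{Ro}.

For bounded $n$ we need a linear form in four logarithms, one of which is very small. Shorey \cite{Sh} observed that Baker's bounds improve when the numbers involved are all close to $1$. In Section \ref{seclog} we obtain an improvement when only one of them is.

Throughout, $h(\cdot)$ is the absolute logarithmic Weil height. All constants, implied or named, are effectively computable, and they are absolute unless we say otherwise.

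\section{Reduction To A Chebyshev Equation}\label{secred}

The reduction in this section is of a familiar kind (compare \cite{Y2} and \cite{CM}), but we give the details. Let $D>1$ be squarefree, and let $X_j+Y_j\sqrt D$ be the $j$th power of the fundamental solution of $X^2-DY^2=1$, for $j\ge1$. Cohn \cite{Co} proved that $X_j$ can be a square only if $j\le2$. Bennett and Walsh \cite{BW} proved that, for each squarefree $e>1$, at most one $X_j$ is $e$ times a square.

\begin{lemma}\label{nosq}
If $w\ge2$ and $K\ge1$ are integers, then $T_K(w)U_{K+1}(w)$ is not a square.
\end{lemma}

\begin{proof}
Since $U_{K+1}(w)=wU_K(w)+T_K(w)$, the greatest common divisor of the two factors is $\gcd(T_K(w),w)$. This is $1$ for even $K$ and $w$ for odd $K$. For $K=1$ the product is $2w^2$, and for $K=2$ the factor $U_3(w)=4w^2-1$ is not a square.

If $K\ge3$ and the product is a square, then $T_K(w)$ is a square or $w$ times a square. Take $D$ to be the squarefree part of $w^2-1$, so that $w=X_g$ and $T_K(w)=X_{gK}$ for some $g$. By Cohn's theorem, $X_{gK}$ is not a square. Hence $X_g$ and $X_{gK}$ have the same squarefree part $e>1$, contrary to the theorem of Bennett and Walsh.
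\end{proof}

\begin{prop}\label{red}
If (\ref{pell}) has two solutions in positive integers, then (\ref{eq}) has a solution with $k,l\ge3$ odd and
$$
m>n\ge2,\qquad n^2\mid m^2-1,\qquad \max\{a,b\}<m^2 .
$$
\end{prop}

\begin{proof}
Let $(x_0,y_0)$ and $(w,z_0)$ be the fundamental solutions of the two equations in (\ref{pell}). The values of $y$ in the common solutions are exactly the numbers
$$
y=y_0U_i(x_0)=T_j(w)\qquad(i,j\ge1).
$$
Let $y_1$ be the least of them and $y_2$ another, with indices $(i_1,j_1)$ and $(i_2,j_2)$. Recall that, at any integer argument greater than $1$, we have $\gcd(U_i,U_{i'})=U_{\gcd(i,i')}$. Likewise $\gcd(T_j,T_{j'})$ equals $T_{\gcd(j,j')}$ if $j$ and $j'$ have the same $2$-adic valuation, and equals $1$ otherwise.

Suppose that $j_1$ and $j_2$ have different $2$-adic valuations. Then $\gcd(y_1,y_2)=1$, so $y_0=1$. One of $j_1,j_2$ is even, and the corresponding $y$ satisfies $y=U_i(x_0)=2s^2-1>1$ for some integer $s$. As $U_i(x_0)$ is even for even $i$, we have $i=2K+1$ with $K\ge1$. The identity $U_{2K+1}+1=2T_KU_{K+1}$ now contradicts Lemma \ref{nosq}.

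The valuations are therefore equal, and $\gcd(y_1,y_2)$ is again one of the numbers $y$. By minimality it is $y_1$. Hence $i_2=ki_1$ and $j_2=lj_1$ for integers $k,l>1$, with $l$ odd. Putting $m=T_{i_1}(x_0)$ and $n=y_1$, we obtain $y_2=nU_k(m)=T_l(n)$. Now $T_l(X)/X$ is a polynomial in $4X^2$ with integer coefficients and constant term $\pm l$. Thus $U_k(m)$ is odd, and so is $k$. The remaining assertions follow from $m^2-1=an^2$ and $b\le n^2-1$.
\end{proof}

From now on we consider a solution of (\ref{eq}) with $m>n\ge2$ and $k,l\ge3$ odd. Write
$$
u=U_k(m),\qquad \alpha=m+\sqrt{m^2-1},\qquad \beta=n+\sqrt{n^2-1},
$$
so that $\alpha>\beta>3$ and
\begin{equation}\label{binet}
u=\alpha^{k-1}\,\frac{1-\alpha^{-2k}}{1-\alpha^{-2}}=\frac{\beta^l}{2n}\,(1+\beta^{-2l}).
\end{equation}
In particular,
\begin{equation}\label{size}
\alpha^{k-1}<u<2\alpha^{k-1}\quad\mbox{ and }\quad \tfrac12\beta^{l-1}<u<\beta^{l-1}.
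\end{equation}
Put
$$
\Lambda=(k-1)\log\alpha-\log(1-\alpha^{-2})-l\log\beta+\log(2n).
$$

\begin{lemma}\label{basic}
We have $0<\Lambda<u^{-2}$ and $k<l\ll(\log m)^3$. If, moreover, $n^2\mid m^2-1$, then $n^2<2l$.
\end{lemma}

\begin{proof}
By (\ref{binet}), $\Lambda=\log(1+\beta^{-2l})-\log(1-\alpha^{-2k})$. From (\ref{size}) we obtain $k<l$ and
$$
0<\Lambda<\beta^{-2l}+2\alpha^{-2k}<(\beta^{-2}+8\alpha^{-2})\,u^{-2}<u^{-2}.
$$
By Baker and W\"ustholz \cite{BWu}, a nonzero form $\sum_{i=1}^3 b_i\log\alpha_i$, with integers $|b_i|\le B$, $B\ge3$, and positive $\alpha_i$ in a real field of degree at most $4$, has absolute value at least
$$
\exp\Big(-O\Big(\log B\prod_{i=1}^3\max\{1,h(\alpha_i)\}\Big)\Big).
$$
Applying this to $\alpha$, $\beta$ and $2n/(1-\alpha^{-2})$ gives
$$
l\log n\ll\log u\ll(\log m)^2\log n\,\log l ,
$$
whence $l\ll(\log m)^3$. Finally, $U_k$ is an even polynomial with $U_k(1)=k$, so $u\equiv k\pmod{m^2-1}$. Also $u=T_l(n)/n\equiv\pm l\pmod{n^2}$. If $n^2\mid m^2-1$, then $n^2$ divides one of the positive integers $l\pm k$.
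\end{proof}

\section{Three Lemmas On Binomial Functions}\label{seclem}

Our aim in this section and the next is to show that the inequalities
\begin{equation}\label{hyp}
1/\eps\le\log n\le\eps\log m
\end{equation}
cannot hold if $\eps$ is small enough. We assume that they do hold, with $0<\eps<1/3$, and set
$$
\kappa=\frac{\log u}{\log m},\qquad\lambda=\frac{\log u}{\log n}.
$$
Then
\begin{equation}\label{kl}
2\le k-1<\kappa\le\eps\lambda\quad\mbox{ and }\quad\lambda\le\eps\log u .
\end{equation}
Thus any quantity of size $e^{O(\lambda)}$ is $u^{O(\eps)}$.

The \emph{weight} of a monomial $X^iY^jZ^t$ is $i/\kappa+j/\lambda+t$. A monomial of weight $\rho$ takes the value $u^{-\rho}$ at $(1/m,1/n,1/u)$. We write
$$
P=(1/m,1/n),\qquad \partial_{i,j}=\frac{1}{i!\,j!}\,\frac{\partial^{i+j}}{\partial X^i\,\partial Y^j}.
$$
If $f(X,Y)\not\equiv0$ is holomorphic near $P$, its \emph{index} $\ind f$ is the least value of $i/\kappa+j/\lambda$ for which $\partial_{i,j}f(P)\ne0$.

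By a \emph{binomial function} we mean
$$
\theta=(1-X)^{e_1}(1+X)^{e_2}(1-Y)^{e_3}(1+Y)^{e_4},\qquad 4e_s\in\mathbb Z,\quad|e_s|\le1,
$$
defined for $|X|,|Y|<1$ with $\theta(0,0)=1$. For such an exponent $e$ we have $8^j\binom ej\in\mathbb Z$ and $|\binom ej|\le1$. Hence the coefficient of $X^iY^j$ in $\theta$ lies in $8^{-i-j}\mathbb Z$ and has absolute value at most $(i+1)(j+1)$. Binomial functions whose exponent vectors are distinct modulo $\mathbb Z^4$ have distinct monodromy characters, and so are linearly independent over $\mathbb C(X,Y)$.

\begin{lemma}\label{den}
Let $\omega=i/\kappa+j/\lambda$ and $q_{i,j}=8^{i+j}(m^2-1)^i(n^2-1)^j$. Then $q_{i,j}\le u^{3\omega}$. If $\theta$ is a binomial function and $A\in\mathbb Z[X,Y]$ has degrees at most $D_1$ in $X$ and $D_2$ in $Y$, where $D_1,D_2\in\mathbb Z$, then
$$
q_{i,j}\,m^{D_1}n^{D_2}\,\frac{\partial_{i,j}(\theta A)(P)}{\theta(P)}\in\mathbb Z .
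$$
\end{lemma}

\begin{proof}
The first assertion holds because $m>n>8$ and $m^in^j=u^\omega$. By Leibniz's rule,
\begin{equation}\label{der}
8^{i+j}(1-X^2)^i(1-Y^2)^j\,\frac{\partial_{i,j}\theta}{\theta}\in\mathbb Z[X,Y],
\end{equation}
and this polynomial has degrees at most $i$ in $X$ and $j$ in $Y$. Therefore $q_{i,j}\,\partial_{i',j'}\theta(P)/\theta(P)$ is an integer whenever $i'\le i$ and $j'\le j$. Another application of Leibniz's rule finishes the proof.
\end{proof}

\begin{lemma}\label{upper}
Let $c\ge1$ and $0\le\rho\le c$. Suppose that $G(X,Y,Z)$ is holomorphic, with $|G|\le u^{c\eps}$, on the closed polydisc $|X|,|Y|,|Z|\le1/2$, and that its Taylor series contains no monomial of weight less than $\rho$. Then, with $\omega=i/\kappa+j/\lambda$,
$$
|\partial_{i,j}G(1/m,1/n,1/u)|\le u^{\omega-\rho+O_c(\eps)} .
$$
\end{lemma}

\begin{proof}
By Cauchy's inequalities and the bound $\binom{i'}{i}\le2^{i'}$, the left side is at most
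$$
u^{\omega+c\eps}\sum(4/m)^{i'}(4/n)^{j'}(4/u)^{t},
$$
the sum being over the monomials $X^{i'}Y^{j'}Z^t$ of weight at least $\rho$. Since $n^{3\eps}>8$, we have $4/w\le\frac12w^{-(1-3\eps)}$ for $w=m,n,u$. The sum is therefore at most $8u^{-(1-3\eps)\rho}$.
\end{proof}

For the third lemma we need Roth's lemma in two variables \cite[Lemma 6.3.7]{BG}. Let $R\in\mathbb Z[X,Y]$ be nonzero, with coefficients of absolute value at most $M$ and degrees at most $d_1$ in $Y$ and $d_2$ in $X$, where $d_1,d_2\ge1$. If $0<\sigma\le1/2$,
$$
d_2\le\sigma d_1\quad\mbox{ and }\quad\log M+8d_1\le\sigma\min\{d_1\log n,\ d_2\log m\},
$$
then $\partial_{i,j}R(P)\ne0$ for some $i,j$ with $i/d_2+j/d_1\le4\sqrt\sigma$.

\begin{lemma}\label{index}
Let $c\ge1$, and let $\eps$ be sufficiently small in terms of $c$. For $1\le s\le N$, where $N\le c$, let $g_s=\theta_sA_s$. Here $\theta_s$ is a binomial function, and $A_s\in\mathbb Z[X,Y]$ has degrees at most $c\kappa$ in $X$ and $c\lambda$ in $Y$, and coefficients of absolute value at most $u^{c\eps}$. Suppose either that $\kappa\ge1/\eps$ or that no $g_s$ depends on $X$. If $f\not\equiv0$ is any complex linear combination of the $g_s$, then $\ind f=O_c(\sqrt\eps)$.
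\end{lemma}

\begin{proof}
Implied constants in this proof depend on $c$. After discarding some of the $g_s$, we may assume that they are linearly independent over $\mathbb C$. Then some generalized Wronskian
$$
W=\det\big(\partial_{i_r,j_r}g_s\big)_{1\le r,s\le N},\qquad i_r+j_r<N,
$$
is not identically zero (see \cite{BoDu} for this criterion for power series). By (\ref{der}),
$$
R=\frac{\big(8(1-X^2)(1-Y^2)\big)^{N^2}\,W}{\theta_1\cdots\theta_N}
$$
is a nonzero polynomial with integer coefficients of size $u^{O(\eps)}$. Its degrees are at most $d_1=\lceil c'\lambda\rceil$ in $Y$ and $d_2=\lceil c'\kappa\rceil$ in $X$, for some $c'\ge1$ depending only on $c$. Both $d_1\log n$ and $d_2\log m$ are at least $\log u$. By (\ref{kl}), Roth's lemma applies with $\sigma=O(\eps)$, and so $\ind W=\ind R=O(\sqrt\eps)$.

Choose $s$ so that $g_s$ occurs in $f$ with a nonzero coefficient. Replacing $g_s$ by $f$ multiplies $W$ by that coefficient. Expanding along the $s$th column, we find that
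$$
\ind W\ge\ind f-\max_r\,(i_r/\kappa+j_r/\lambda).
$$
The maximum is at most $N\eps$. Indeed, $\lambda\ge1/\eps$ by (\ref{kl}), and either $\kappa\ge1/\eps$ or, since $W\not\equiv0$, every $i_r$ is zero.
\end{proof}

\section{Two Auxiliary Functions}\label{secaux}

We will use Siegel's lemma in its simplest form. A system of $M$ homogeneous linear equations in $N>M$ unknowns, with integer coefficients of absolute value at most $B\ge1$, has a nonzero integer solution with entries of absolute value at most $(NB)^{M/(N-M)}$.

The parity of $k$ and $l$ enters through the identities
$$
T_{2K+1}(X)\pm1=(X\pm1)\big(U_{K+1}(X)\mp U_K(X)\big)^2 .
$$
Put $v=T_k(m)$ and $\delta=\sqrt{m^2-1}$, so that $v^2=\delta^2u^2+1$. Since $nu=T_l(n)$, there are positive integers $p_1,p_2,p_3$ with
$$
v+1=(m+1)p_1^2,\qquad nu+1=(n+1)p_2^2,\qquad nu-1=(n-1)p_3^2 .
$$
Define $\psi(Z)=(\delta^2+Z^2)^{1/2}$ and
$$
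\theta_1=\Big(\frac{1-X}{1+X}\Big)^{1/4},\qquad\theta_2=(1+Y)^{-1/2},\qquad\theta_3=(1-Y)^{-1/2},
$$
$$
\phi_1=\Big(\frac{\psi(Z)+Z}{\delta}\Big)^{1/2},\qquad\phi_2=\Big(1+\frac Zn\Big)^{1/2},\qquad\phi_3=\Big(1-\frac Zn\Big)^{1/2},
$$
all branches being positive at the origin. For $s=1,2,3$, set
$$
\theta_{s+3}=\theta_1^2\,\theta_s,\qquad\phi_{s+3}=\frac{m+1}{\delta}\,\phi_s,\qquad p_{s+3}=p_s .
$$
As $\theta_1(P)^2=\delta/(m+1)$, we have
\begin{equation}\label{val}
\psi(1/u)=\frac vu\quad\mbox{ and }\quad\theta_s(P)\,\phi_s(1/u)=\frac{p_s}{\sqrt u}\qquad(1\le s\le6).
\end{equation}
The binomial functions $\theta_1,\dots,\theta_6$ are linearly independent over $\mathbb C(X,Y)$. The functions $\psi$ and $\phi_s$ are holomorphic and $O(m)$ on $|Z|\le1$, and their Taylor coefficients lie in $\mathbb Q(\delta)$.

\begin{prop}\label{large}
There is an absolute constant $\eps_1>0$ such that, if (\ref{hyp}) holds with $\eps=\eps_1$, then $k<1+1/\eps_1$.
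\end{prop}

\begin{proof}
Let $\eps$ be small, and suppose that (\ref{hyp}) holds and $k\ge1+1/\eps$. Then $\kappa\ge1/\eps$, that is, $m\le u^\eps$. Consider
$$
F(X,Y,Z)=\sum_{s=1}^6\theta_s(X,Y)\,\phi_s(Z)\,\big(A_s(X,Y,Z)+\psi(Z)B_s(X,Y,Z)\big),
$$
where $A_s,B_s\in\mathbb Z[X,Y,Z]$ have degrees at most $30\kappa$, $30\lambda$ and $30$ in $X$, $Y$ and $Z$, respectively. We require that the Taylor series of $F$ contain no monomial of weight less than $95$.

The number of unknown coefficients is $O(\kappa\lambda)$, and it is at least
$$
12\cdot30^3\kappa\lambda=324000\,\kappa\lambda .
$$
Comparing with the volume of a simplex, we see that at most $98^3\kappa\lambda/6$ monomials have weight less than $95$. Each gives one linear equation over $\mathbb Q(\delta)$, hence two over $\mathbb Q$. There are thus fewer than $314000\,\kappa\lambda$ equations.

Only the first $95$ Taylor coefficients of $\phi_s$ and $\psi\phi_s$ occur. After multiplication by a common positive integer of size $m^{O(1)}$, these take the form $g+g'\delta$ with integers $g,g'$ of size $m^{O(1)}$. On clearing denominators, our equations therefore have integer coefficients of size $e^{O(\lambda)}m^{O(1)}=u^{O(\eps)}$. Siegel's lemma provides polynomials $A_s,B_s$, not all zero, with coefficients of size $u^{O(\eps)}$.

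We claim that $f(X,Y)=F(X,Y,1/u)$ is not identically zero. Otherwise, the independence of the $\theta_s$ gives
$$
A_s(X,Y,1/u)+\psi(1/u)B_s(X,Y,1/u)\equiv0
$$
for every $s$. Taking the coefficient of a suitable $X^iY^j$ for a suitable $s$, we obtain $A,B\in\mathbb Z[Z]$, not both zero, with $A(1/u)+\psi(1/u)B(1/u)=0$. Then $1/u$ is a root of
$$
A(Z)^2-(\delta^2+Z^2)B(Z)^2\in\mathbb Z[Z].
$$
This polynomial is nonzero, because $\delta^2+Z^2$ is not a square in $\mathbb Q(Z)$. Its leading coefficient is thus a nonzero multiple of $u$ of size $u^{O(\eps)}$, which is impossible for small $\eps$. This proves the claim.

Now $f$ is a linear combination of $12\cdot31$ functions of the kind considered in Lemma \ref{index}. Hence $\partial_{i,j}f(P)\ne0$ for some $i,j$ with $\omega=i/\kappa+j/\lambda=O(\sqrt\eps)$. By (\ref{val}),
$$
\sqrt u\;\partial_{i,j}f(P)=\sum_{s=1}^6\frac{p_s}{\theta_s(P)}\;\partial_{i,j}\Big(\theta_s\cdot\big(A_s+\frac vuB_s\big)\Big)(1/m,1/n,1/u).
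$$
By Lemma \ref{den}, this nonzero number becomes an integer on multiplication by
$$
q_{i,j}\,m^{\lfloor30\kappa\rfloor}n^{\lfloor30\lambda\rfloor}u^{31}\le u^{91+3\omega}.
$$
Combining this with Lemma \ref{upper}, applied to $F$ with $\rho=95$, we obtain
$$
u^{-91.5-3\omega}\le|\partial_{i,j}f(P)|\le u^{-95+\omega+O(\eps)} .
$$
For small $\eps$ this is a contradiction.
\end{proof}

When $k$ is bounded, we dispense with the variable $X$ and approximate $\sqrt u$ by a polynomial in $m$, as in the method of Runge \cite{Ru}.

\begin{prop}\label{small}
For each odd $k\ge3$ there is a constant $\eps_2(k)>0$ such that (\ref{hyp}) cannot hold with $\eps=\eps_2(k)$.
\end{prop}

\begin{proof}
Implied constants in this proof depend on $k$. Put $\eta=1/k$, and suppose that (\ref{hyp}) holds with $\eps$ small in terms of $k$. The polynomial $U_k$ has even degree, and its leading coefficient $2^{k-1}$ is a square. Hence $\sqrt{U_k(X)}=S(X)+O(1/X)$ as $X\to+\infty$, for some $S\in\mathbb Q[X]$. The rational number $p_0=S(m)$ has denominator $O(1)$, and $p_0=\sqrt u+O(u^{-\eta})$ because $u<(2m)^k$.

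Put $\theta_0=1$ and $y_s=p_s/(\sqrt u\,\theta_s(P))$ for $s=0,2,3$. Using (\ref{val}), we have
\begin{equation}\label{ys}
y_0=1+O(u^{-1/2-\eta}),\qquad y_2=1+O(u^{-1}),\qquad y_3=1+O(u^{-1}).
\end{equation}
We seek $A_0,A_2,A_3\in\mathbb Z[Y]$, of degrees at most $(\frac12-\frac\eta4)\lambda$, such that $A_0$ has no term of degree less than $(\frac12-\eta)\lambda$ and
$$
R=A_0+\theta_2A_2+\theta_3A_3
$$
has no term of degree less than $\lambda$. There are at least $(1+\frac\eta4)\lambda-1$ unknowns and at most $\lambda+1$ equations. Since $\lambda\ge1/\eps$, Siegel's lemma gives a nonzero solution with coefficients of size $e^{O(\lambda)}=u^{O(\eps)}$. Let
$$
f=\sum_{s=0,2,3}y_s\theta_sA_s=R+\sum_{s=0,2,3}(y_s-1)\,\theta_sA_s .
$$
The $y_s$ are nonzero and $\theta_0,\theta_2,\theta_3$ are linearly independent over $\mathbb C(Y)$, so $f\not\equiv0$. By Lemma \ref{index}, $\partial_{0,j}f(P)\ne0$ for some $j$ with $\omega=j/\lambda=O(\sqrt\eps)$.

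Lemma \ref{den} shows that
$$
\sqrt u\;\partial_{0,j}f(P)=\sum_{s=0,2,3}p_s\,\frac{\partial_{0,j}(\theta_sA_s)(P)}{\theta_s(P)}
$$
is rational, with denominator $O(u^{1/2-\eta/4+3\omega})$. For an upper bound, apply Lemma \ref{upper} to $R$ with $\rho=1$, to $A_0$ with $\rho=\frac12-\eta$, and to $\theta_2A_2$ and $\theta_3A_3$ with $\rho=0$. In view of (\ref{ys}), we obtain
$$
u^{-1+\eta/4-3\omega}\ll|\partial_{0,j}f(P)|\le u^{-1+\omega+O(\eps)} ,
$$
which is false for small $\eps$.
\end{proof}

Condition (\ref{hyp}) becomes stronger as $\eps$ decreases. Taking $\eps_0$ to be the least of $\eps_1$ and the numbers $\eps_2(k)$ with $k<1+1/\eps_1$, we deduce the following.

\begin{cor}\label{dich}
There is an absolute constant $\eps_0>0$ such that either $n<e^{1/\eps_0}$ or $m<n^{1/\eps_0}$.
\end{cor}

\section{A Linear Form In Logarithms}\label{seclog}

It remains to treat bounded $n$. Two of the numbers occurring in $\Lambda$, namely $\alpha$ and $1-\alpha^{-2}$, have height of order $\log m$. The usual estimates for $\log\Lambda$ therefore contain a factor $(\log m)^2$, and do not bound $k$. We will remove one factor $\log m$ by exploiting the closeness of $1-\alpha^{-2}$ to $1$. The proof uses Laurent's interpolation determinants \cite{La}, within Waldschmidt's several-variable version of Schneider's method \cite{Wa}. The saving comes from giving the variables different weights in the Schwarz lemma.

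\begin{prop}\label{lfl}
There is an absolute constant $Q_0$ with the following property. Let $r\in\{1,2\}$, and let $Q\ge Q_0$, $H$, $d$, $b_1,\dots,b_r$ be integers. Let $\xi,\gamma_0,\dots,\gamma_r$ be positive elements of a real number field of degree at most $4$. Suppose that
\begin{itemize}
\item[(i)] $H\ge Q^{32}$, $Q^{32}\le d\le e^Q$, and $|b_i|\le QdH$ for $1\le i\le r$;
\item[(ii)] $h(\xi)\le QH$, $h(\gamma_0)\le QH$, and $h(\gamma_i)\le Q$ for $1\le i\le r$;
\item[(iii)] $0<|\log\gamma_0|\le e^{-H}$;
\item[(iv)] $d\nmid c_1b_1+\dots+c_rb_r$ for all integers $c_i$ with $0<\max|c_i|\le Q^{64}$.
\end{itemize}
Then $\Gamma=d\log\xi-\log\gamma_0-\sum_{i=1}^rb_i\log\gamma_i$ satisfies $|\Gamma|>\exp(-Q^{42}H)$.
\end{prop}

For the rest of this section we assume these hypotheses, with $Q$ large. Put $b_0=1$, $H_0=1$ and $H_i=H$ for $1\le i\le r$, and let
$$
L=Q^7,\qquad S=Q^{32},\qquad D=Q^{40}.
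$$
For a positive integer $M$, let $\Sigma(M)$ be the set of points $(Z_0,\dots,Z_r,W)$ of the group $G=\mathbb C^{r+1}\times\mathbb C^*$ given by
\begin{equation}\label{pts}
Z_i=ds_i+jb_i,\qquad W=\xi^j\gamma_0^{s_0}\cdots\gamma_r^{s_r},
\end{equation}
with integers $0\le s_i<MH_i$ and $0\le j<M$.

\begin{lemma}\label{zero}
No nonzero polynomial of degree less than $DH_i$ in each $Z_i$ and less than $L$ in $W$ vanishes on $\Sigma(4S)$.
\end{lemma}

\begin{proof}
Such a polynomial would vanish at every sum of $r+2$ points of $\Sigma(S)$, a set containing the identity. Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph} then yields a connected algebraic subgroup $G'\ne G$ such that the number $\nu$ of classes of $\Sigma(S)$ modulo $G'$ satisfies $\nu\,\mathcal H(G')\ll\mathcal H(G)$. Here $\mathcal H$ denotes the degree of the closure in $(\mathbb P^1)^{r+2}$ with respect to the multidegree $(DH_0,\dots,DH_r,L)$. In particular, $\mathcal H(G)=(r+2)!\,L\prod_i DH_i$.

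We have $G'=V\times\{1\}$ or $G'=V\times\mathbb C^*$ for a subspace $V$ of $\mathbb C^{r+1}$. Call $I\subset\{0,\dots,r\}$ \emph{admissible} if the unit vectors $\mathbf e_i$, $i\in I$, form a basis of $\mathbb C^{r+1}/V$. In that case $V$ projects isomorphically onto the remaining coordinates, and so $\mathcal H(G')\ge\prod_{i\notin I}DH_i$. For every admissible $I$, therefore,
$$
\nu\ll L\prod_{i\in I}DH_i\le Q^{31}\prod_{i\in I}SH_i .
$$
As $S=Q^{32}$, we will have a contradiction once we find an admissible $I$ with
\begin{equation}\label{need}
\nu\ge S\prod_{i\in I}SH_i .
\end{equation}
Let $V_0$ be the hyperplane $Z_0=0$. There are four cases.

(a) Suppose that $V=\mathbb C^{r+1}$. Then $G'=V\times\{1\}$ and $I=\emptyset$. Since $\gamma_0\ne1$, varying $s_0$ gives $\nu\ge S$.

(b) Suppose that $V=V_0$. Then $I=\{0\}$, and $ds_0+j$ takes $S^2$ values because $d\ge S$.

(c) Suppose that $V\not\subset V_0$ and $\mathbf e_0\notin V$. Then there are admissible sets $I$ and $I'$, of the same size, with $0\in I$ and $0\notin I'$. Varying $s_i$ for $i\in I'$ gives
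$$
\nu\ge\prod_{i\in I'}SH_i=H\prod_{i\in I}SH_i,
$$
and (\ref{need}) follows from $H\ge S$.

(d) In the remaining case, $V=\mathbb C\times V'$ or $V=\{0\}\times V'$, where $V'\subset\mathbb C^r$ has codimension $g\ge1$. It suffices to show that the vectors $(ds_i+jb_i)_{1\le i\le r}$ occupy at least $S(SH)^g$ classes modulo $V'$. Indeed, when $V=\{0\}\times V'$, varying $s_0$ supplies the additional factor $S$ needed in (\ref{need}).

If $V'=0$, these vectors are all distinct by (iv), and there are $S(SH)^r$ of them. Otherwise $r=2$, $g=1$, and $V'$ is a line $c_1Z_1+c_2Z_2=0$. If this line is not defined over $\mathbb Q$, varying $s_1$ and $s_2$ gives $(SH)^2$ classes. So take $c_1$ and $c_2$ to be coprime integers, with $|c_1|\ge|c_2|$ by symmetry. If $|c_1|\ge S$, the $S^2H$ numbers $c_1s_1+c_2s_2$ with $s_1<SH$ and $s_2<S$ are distinct. If $|c_1|<S$, then (iv) gives $d\nmid j(c_1b_1+c_2b_2)$ for $0<j<S$. The $S^2H$ numbers $dc_1s_1+j(c_1b_1+c_2b_2)$ are then distinct.
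\end{proof}

\begin{proof}[Proof of Proposition \ref{lfl}]
Put $\Omega=Q^{42}H$, and suppose that $|\Gamma|\le e^{-\Omega}$. Consider the $N=LD^{r+1}H^r$ polynomials
$$
\binom{Z_0}{\tau_0}\cdots\binom{Z_r}{\tau_r}W^t\qquad(0\le\tau_i<DH_i,\quad0\le t<L).
$$
By Lemma \ref{zero}, there are $N$ points of $\Sigma(4S)$ at which the values of these polynomials form a nonzero determinant $\Delta$. At each of these points,
\begin{equation}\label{Z}
|Z_i|\le8SQdH_i\le dDH_i .
\end{equation}
We will also use $\log N\ll H$ and the elementary inequality
\begin{equation}\label{bin}
\left|\binom Z\tau\right|\le e^M\Big(1+\frac{|Z|}{M}\Big)^M\qquad(Z\in\mathbb C,\quad0\le\tau\le M).
\end{equation}

We first bound $\Delta$ from below. It is the value at $(\xi,\gamma_0,\dots,\gamma_r)$ of a polynomial with integer coefficients, whose degree is at most $4NLS$ in $\xi$ and at most $4NLSH_i$ in $\gamma_i$. By (\ref{Z}), (\ref{bin}) and $\log d\le Q$, the sum $\mathcal L$ of the absolute values of its coefficients satisfies $\log\mathcal L\ll NQ^{41}H$. Liouville's inequality \cite[Proposition 3.14]{Wa}, together with (ii), gives
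\begin{equation}\label{low}
\log|\Delta|\ge-3\log\mathcal L-16NLS\Big(h(\xi)+\sum_{i=0}^rH_ih(\gamma_i)\Big)\ge-O(NQ^{41}H).
\end{equation}

For the upper bound, attach to the point (\ref{pts}) a further coordinate $Z_{r+1}=j\Gamma/d$. Then
$$
W=\exp\Big(Z_{r+1}+\frac1d\sum_{i=0}^rZ_i\log\gamma_i\Big).
$$
Substituting this expression for $W$ turns our $N$ polynomials into entire functions of $Z_0,\dots,Z_{r+1}$. Let $\Psi(\zeta)$ be the determinant of their values at the $N$ points
$$
(\zeta^HZ_0,\ \zeta Z_1,\ \dots,\ \zeta Z_r,\ \zeta^\Omega Z_{r+1}).
$$
Thus $\Psi$ is entire and $\Psi(1)=\Delta$.

Give the variables $Z_0,Z_1,\dots,Z_r,Z_{r+1}$ the weights $H,1,\dots,1,\Omega$. Expand each function in its Taylor series, and expand $\Psi$ by multilinearity. A term vanishes unless the $N$ monomials chosen are distinct, and it carries the power of $\zeta$ given by the sum of their weights. The number of monomials of weight less than $\Omega$ is at most
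$$
(\Omega/H)\,\Omega^r=Q^{42(r+1)}H^r=Q^{2(r+1)-7}N\le N/2 .
$$
Hence $\Psi$ has a zero of order at least $N\Omega/2$ at $\zeta=0$.

Now let $|\zeta|=e$. By (\ref{Z}) and (\ref{bin}), the logarithm of the absolute value of each product of binomial coefficients is at most
$$
O\big(D(H+Q)+DHQ\big)=O(Q^{41}H).
$$
Further, $|\zeta^H\log\gamma_0|\le1$ by (iii), $|\zeta^\Omega\Gamma|\le1$ by assumption, and $|\log\gamma_i|\le4Q$ for $i\ge1$ by (ii). By (\ref{Z}), the logarithm of the absolute value of each exponential factor is therefore at most $O(LSQ^2H)=O(Q^{41}H)$. The Schwarz lemma now yields
$$
\log|\Delta|\le-\tfrac12NQ^{42}H+O(NQ^{41}H),
$$
which contradicts (\ref{low}) for large $Q$.
\end{proof}

\section{The Proofs Of Theorems \ref{main} And \ref{cheb}}

We begin with Theorem \ref{cheb}. We may assume that $m>n$ and, by Corollary \ref{dich}, that $n<e^{1/\eps_0}$. It is then enough to bound $m$ by an absolute constant.

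We first bound $k$. Suppose that $d=k-1$ is large, and put
$$
Q=\lceil\log d\rceil,\qquad H=\lfloor\log m\rfloor,\qquad\gamma=1-\alpha^{-2}.
$$
Lemma \ref{basic} and (\ref{size}) give
\begin{equation}\label{app}
H\gg d^{1/3},\qquad l\ll dH,\qquad0<\Lambda<e^{-2dH}.
\end{equation}
Also $0<|\log\gamma|\le e^{-2H}$, the heights of $\alpha$ and $\gamma$ are $O(H)$, and those of $\beta$ and $2n$ are $O(1)$. For large $d$, both $d$ and $H$ exceed any fixed power of $Q$.

In Proposition \ref{lfl}, take $r=2$ and
$$
\xi=\alpha,\qquad(\gamma_0,\gamma_1,\gamma_2)=\Big(\gamma,\ \beta,\ \frac1{2n}\Big),\qquad(b_1,b_2)=(l,1).
$$
Then $\Gamma=\Lambda$. Conditions (i), (ii) and (iii) hold, while the conclusion fails by (\ref{app}). So (iv) must fail, and there are integers $c_1,c_2,q$ with
$$
c_1l+c_2=qd,\qquad0<\max\{|c_1|,|c_2|\}\le Q^{64}.
$$
Here $c_1\ne0$, since $d>Q^{64}$, and $|q|\ll Q^{64}H$. It follows that
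$$
c_1\Lambda=d\log\big(\alpha^{c_1}\beta^{-q}\big)-\log\big(\gamma^{c_1}\big)-\log\big(\beta^{-c_2}(2n)^{-c_1}\big).
$$
We apply Proposition \ref{lfl} to this form, with $r=1$, $b_1=1$ and $Q^{65}$ in place of $Q$. The three numbers in parentheses have heights $O(Q^{64}H)$, $O(Q^{64}H)$ and $O(Q^{64})$, and
$$
0<|\log(\gamma^{c_1})|\le Q^{64}e^{-2H}\le e^{-H}.
$$
Thus (i), (ii) and (iii) hold again. This time (iv) holds as well, because $d>Q^{65\cdot64}$. We conclude that
$$
\exp\big(-Q^{65\cdot42}H\big)<|c_1\Lambda|<Q^{64}e^{-2dH},
$$
which is false for large $d$. Hence $k$ is bounded.

Only finitely many pairs $(n,k)$ remain. For each of them, (\ref{eq}) implies
\begin{equation}\label{hyper}
\big((n^2-1)U_l(n)\big)^2=(n^2-1)\big(n^2U_k(m)^2-1\big).
\end{equation}
The polynomial $n^2U_k(X)^2-1$ is negative at the $k-1$ points $\cos(j\pi/k)$, $1\le j<k$. It is positive at the $k$ interlacing points $\cos((2j-1)\pi/(2k))$, $1\le j\le k$, where $|U_k|\ge1$. Its $2(k-1)\ge4$ zeros are therefore simple. By a theorem of Baker \cite{Ba}, the integer solutions of $Y^2=g(X)$ are effectively bounded whenever $g\in\mathbb Z[X]$ has at least three simple zeros. Applied to (\ref{hyper}), this bounds $m$ and proves Theorem \ref{cheb}.

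Finally, suppose that (\ref{pell}) has two solutions in positive integers, and let $m,n,k,l$ be as in Proposition \ref{red}. Since $n^2\mid m^2-1$, Lemma \ref{basic} and Theorem \ref{cheb} give
$$
n^2<2l\ll(\log m)^3\ll(\log n)^3 .
$$
So $n$ is bounded by an absolute constant, and hence so is $\max\{a,b\}<m^2<n^{2C_2}$. Theorem \ref{main} follows.

\end{document}
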